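\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\roman*)$}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qalg}{\overline{\Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
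\newcommand{\cX}{\mathcal{X}}
\newcommand{\OK}{\cO_{\cK}}
\newcommand{\sm}{\mathfrak{j}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\nh}{\operatorname{h}_{\operatorname{W}}}
\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\title[Singular moduli that are $S$-integral]{Singular moduli that are $S$-integral fall into boundedly many Galois orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha$ be an algebraic number of degree $d$ and let $S$ be a set of $s$ prime numbers.
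We prove that the singular moduli $\sm$ for which $\sm-\alpha$ is an $S$-unit lie in at most $(2d(s+1))^{\kappa}$ Galois orbits, with $\kappa$ an absolute constant.
We also bound their discriminants by a fixed polynomial in $d$, the logarithmic height of $\alpha$ and the largest element of $S$.
The proofs rest on a lower bound for the $p$-adic distance from $\alpha$ to a singular modulus that is uniform in $p$ and $\alpha$, and on a dispersion estimate that holds at polynomially many places at once.
Similar bounds follow for every modular function defined over $\Qalg$ that is not a modular unit.
\end{abstract}

\maketitle

\section{Introduction}

The $j$-invariants of elliptic curves with complex multiplication are called \emph{singular moduli}.
They are algebraic integers, and two of them are conjugate over $\Q$ exactly when the corresponding endomorphism rings have the same discriminant.
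Since the work of Gross and Zagier \cite{GZ85}, much attention has been paid to the primes that divide their differences.

Habegger proved that, for a fixed algebraic number $\alpha$, the difference $\sm-\alpha$ is a unit for only finitely many singular moduli $\sm$ \cite{Hab15}.
When $\alpha$ is itself a singular modulus there are no such $\sm$, by Bilu, Habegger and K\"uhne \cite{BHK20} for $\alpha=0$ and by Li \cite{Li21} in general.
Still for a singular modulus $\alpha$, Herrero, Menares and Rivera-Letelier extended Habegger's finiteness theorem from units to $S$-units, for any finite set of primes $S$ \cite[Main Theorem]{HMR24}.
Their proof bounds neither the number of solutions nor their size, and for other $\alpha$ it depends on a conjecture about $p$-adic approximation.

We treat every algebraic $\alpha$, and we bound both the number of Galois orbits and the size of the solutions.
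The first bound does not involve the height of $\alpha$ or the size of the primes in $S$.
Call a singular modulus $\sm$ \emph{$S$-integral relative to $\alpha$} if $\sm\ne\alpha$ and every prime ideal in the numerator of $\sm-\alpha$ lies above $S$.
This holds in particular if $\sm-\alpha$ is an $S$-unit.

\begin{mainthm}
There is an absolute constant $\kappa$ with the following property.
Let $\alpha$ be an algebraic number of degree $d$ and absolute logarithmic Weil height $\nh(\alpha)$.
Let $S$ be a set of $s$ prime numbers, and put $P\coloneqq\max(S\cup\{2\})$.
Let $\cD$ be the set of discriminants of the singular moduli that are $S$-integral relative to $\alpha$.
\begin{enumerate}
\item Every $D$ in $\cD$ satisfies $|D|\le\bigl(dP(1+\nh(\alpha))\bigr)^{\kappa}$.
\item With at most $2d(s+1)$ exceptions, every $D$ in $\cD$ satisfies $|D|\le(2d(s+1))^{\kappa}$.
In particular, $\#\cD\le(2d(s+1))^{\kappa+1}$.
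\end{enumerate}
\end{mainthm}

Thus, for fixed $\alpha$ and large $|D|$, the numerator of $\sm-\alpha$ has a prime factor of residue characteristic $\gg_\alpha|D|^{1/\kappa}$.
Polynomial growth in $d$, $s$ and $P$ cannot be avoided, see Section~\ref{ss:notes}.

\subsection{Singular moduli that are partly $S$-integral}

For each place $v$ of $\Q$, let $\C_v$ be the completion of an algebraic closure of $\Q_v$, with the usual normalization of $|\cdot|_v$, and fix an embedding of $\Qalg\subset\C$ in $\C_v$.
For $x$ and $y$ in $\C_v$ put
\[
\lambda_v(x,y)\coloneqq\log\frac{\max\{1,|x|_v,|y|_v\}}{|x-y|_v},
\]
which is $+\infty$ if $x=y$.
If $v$ is a prime $p$ and $|x|_p\le1$, then $\lambda_p(x,y)=\max\{0,-\log|x-y|_p\}$.

For distinct $x$ and $y$ in $\Qalg$, let $m_v(x,y)$ be the mean of $\lambda_v$ over the orbit of the pair $(x,y)$ under $\Gal(\Qalg|\Q)$.
By the product formula, $\sum_v m_v(x,y)$ is the height $\nh(x,y)$ of the point $[1:x:y]$, which is at least $\max\{\nh(x),\nh(y)\}$.
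Put
\[
m_S(x,y)\coloneqq\sum_{v\in S\cup\{\infty\}}m_v(x,y).
\]
If $\sm$ is $S$-integral relative to $\alpha$, then $m_S(\sm,\alpha)=\nh(\sm,\alpha)$.
So the Main Theorem is the case $\theta=1$ of the next result.

\begin{theoalph}\label{t:A}
For every $\theta$ in $(0,1]$, the Main Theorem holds, with $\kappa$ depending only on $\theta$, for the set $\cD$ of discriminants of the singular moduli $\sm\neq\alpha$ such that
\begin{equation}\label{eq:theta}
m_S(\sm,\alpha)\ge\theta\nh(\sm,\alpha).
\end{equation}
If $\kappa$ is also allowed to depend on $s$, then it can be computed effectively.
\end{theoalph}

Small values of $\theta$ give access to other curves.
As in \cite{HMR24}, a \emph{modular function defined over $\Qalg$} is a meromorphic function on the upper half-plane $\HH$ that is algebraic over $\Qalg(j)$.
It is a \emph{modular unit} if it has neither zeros nor poles in $\HH$.

\begin{coro}\label{c:modular}
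Let $f$ be a nonconstant modular function defined over $\Qalg$ that is not a modular unit.
There is a constant $\kappa_f$ such that, for all $S$, $s$ and $P$ as above, the following holds.
The quadratic points $\tau$ of $\HH$ at which $f(\tau)$ is an $S$-unit have at most $(s+2)^{\kappa_f}$ different discriminants, all of absolute value at most $P^{\kappa_f}$.
\end{coro}

No genus or congruence condition is imposed.
The corollary contains Theorems~A and~D of \cite{HMR24} and makes the conclusions of Corollaries~5.1 and~5.2 there unconditional.
Modular units have to be excluded, by \cite[Corollary~2.5$(ii)$]{HMR24}.

\subsection{Dispersion at many places}

For a discriminant $D<0$, let $\cO_D$ be the order of discriminant $D$ and $\Lambda_D$ the set of singular moduli of discriminant $D$.
The class group $\Pic(\cO_D)$, whose order is denoted by $h(D)$, acts simply transitively on $\Lambda_D$.

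\begin{theoalph}\label{t:B}
For every $\varepsilon$ in $(0,1)$ there is $\delta>0$ with the following property.
Let $D$ be a discriminant, $G$ a subgroup of $\Pic(\cO_D)$, and $S$ a set of $s$ primes with $s+2\le|D|^{\delta}$.
For each $v$ in $S\cup\{\infty\}$ choose $\alpha_v$ in $\C_v$ and a $G$-orbit $O_v$ in $\Lambda_D$.
Let $O_v'$ be obtained from $O_v$ by deleting one point at which $\lambda_v(\cdot,\alpha_v)$ is largest.
Then
\[
\sum_{v\in S\cup\{\infty\}}\ \sum_{\sm\in O_v'}\lambda_v(\sm,\alpha_v)
\le\varepsilon\,\#G\log|D|+|D|^{\frac12-\delta}.
\]
If $\delta$ is also allowed to depend on $s$, then it can be computed effectively.
\end{theoalph}

This takes the place of the qualitative dispersion theorem \cite[Theorem~B]{HMR24}, in which the place, the point and the base field are fixed.

\subsection{Uniform approximation by singular moduli}

The points deleted in Theorem~\ref{t:B} are controlled by a transcendence estimate.
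Put $p_v\coloneqq p$ if $v$ is a prime $p$, and $p_\infty\coloneqq2$.

\begin{theoalph}\label{t:C}
There is an effective absolute constant $A$ such that, for every place $v$ of $\Q$, every algebraic number $\alpha$ of degree $d$ and every singular modulus $\sm\ne\alpha$ of discriminant $D$,
\[
\lambda_v(\sm,\alpha)\le\bigl(p_v\,d\,(1+\nh(\alpha))\log|D|\bigr)^{A}.
\]
\end{theoalph}

For $v=\infty$ this follows from lower bounds for linear forms in elliptic logarithms, as in \cite{Hab15}.
The main case is that of a prime of supersingular reduction.
There we construct an abelian surface whose reduction contains an elliptic curve of small degree, and this curve forces an interpolation determinant to be divisible by a high power of $p$.
For fixed $p$ and $\alpha$, \cite[Conjecture~1.3]{HMR24} asks for a bound that is linear in $\log|D|$.
We neither prove nor use that statement.
What matters here is the dependence on $p$ and $\alpha$.

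\subsection{Notes and references}\label{ss:notes}

If $D$ is fundamental and prime to $3$, then the norm of an element of $\Lambda_D$ has no prime factor larger than $3|D|/4$ \cite{GZ85}.
So for $\alpha=0$ and $S$ the set of primes up to $X$, we have $\#\cD\gg X$.
Next, let $H_D$ be the Hilbert class polynomial and let $\alpha$ satisfy $\prod_{|D|\le X}H_D(\alpha)=1$.
Then $d\le X^{O(1)}$, and $\#\cD\gg X$ already for $S=\emptyset$.
Hence the bound for $\#\cD$ is optimal apart from the value of $\kappa$.

Some exceptions should be allowed in item~$(ii)$.
Indeed, Bunyakovsky's conjecture predicts that $|H_D(\alpha)|$ is prime for some integer $\alpha$, and then $D$ occurs with $d=s=1$.
On the other hand, we have not been able to answer the following question.
Item~$(ii)$ gives a positive answer up to $2d(s+1)$ discriminants.

\begin{question}
Does item~$(i)$ of the Main Theorem hold without the factor $1+\nh(\alpha)$?
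\end{question}

When $\alpha$ is a singular modulus, effective results for special sets $S$ are due to Campagna \cite{Cam21} and to Campagna and Pengo \cite{CP23}.
The need for a result when $\alpha$ is not a singular modulus is pointed out by Wang \cite[Remark~1]{Wan26}.
For torsion points in place of singular moduli, finiteness is a theorem of Baker, Ih and Rumely \cite{BIR08}.
Uniform versions of it were found by Yap \cite{Yap23}, where the device of allowing exceptional Galois orbits at each place already appears.

The comparison of a height lower bound with local estimates is the strategy of \cite{Hab15,HMR24}.
Section~\ref{s:discs} uses a familiar principle, that congruent curves cannot both have endomorphisms of small degree; compare \cite{GZ85,Kan89,Cha18} and \cite[Proposition~4.1]{HMR24}.
Archimedean counts of the same kind are in \cite{BHK20}.
The use of Rankin--Selberg subconvexity to distribute suborbits among supersingular curves is due to Michel \cite{Mic04}.
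Interpolation determinants are due to Laurent, see \cite{Lau94}, and our use of a zero estimate follows Masser and W\"ustholz \cite{MW90}.
At ordinary primes we exploit the action of Frobenius on singular moduli, as does \cite{Hab14}.

\subsection{Organization and conventions}

Section~\ref{s:discs} bounds the number of singular moduli in a small disc, uniformly in the place.
Theorem~\ref{t:B} is proved in Section~\ref{s:dispersion} and Theorem~\ref{t:C} in Section~\ref{s:approximation}; these two sections are independent of each other.
Section~\ref{s:proof} contains the proofs of Theorem~\ref{t:A} and Corollary~\ref{c:modular}.

Implied constants are absolute unless a subscript indicates otherwise.
Those in Sections~\ref{s:discs} and~\ref{s:approximation} are effective.
We write $\sqrt D=i|D|^{1/2}$, $k=\Q(\sqrt D)$ and $D=d_k\fc^2$, where $d_k$ is the discriminant of $k$ and $\fc$ is the conductor.
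The endomorphism ring of an elliptic curve $E$ with $j(E)$ in $\Lambda_D$ is identified with $\cO_D$ through its action on $\Lie E$.
The class of an invertible ideal $\fb$ then sends $j(E)$ to $j(E/E[\fb])$.
Standard facts on complex multiplication can be found in \cite[Chapters~8, 10 and~13]{Lan87}.

We use the elementary bounds $h(D)\ll_\epsilon|D|^{1/2+\epsilon}$ and $\nh(\sm)\ll|D|^{1/2}$ for $\sm$ in $\Lambda_D$.
By \cite[Propositions~4.1 and~4.3]{BHK20}, once $|D|$ exceeds an effective absolute constant we also have
\begin{equation}\label{eq:heights}
\nh(\sm)\ge\log|D|\qquad\text{and}\qquad h(D)\nh(\sm)\ge|D|^{1/2}.
\end{equation}
Finally, $\Phi_n(X,Y)$ is the modular polynomial for cyclic isogenies of degree $n$.
Kronecker's congruence states that $\Phi_p\equiv(X^p-Y)(X-Y^p)$ modulo $p$.

\section{Singular moduli in a small disc}\label{s:discs}

This section is devoted to the following separation and counting estimates.

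\begin{proposition}\label{p:discs}
There is an absolute constant $A_1\ge1$ such that the following holds for every place $v$ and every $\alpha$ in $\C_v$.
\begin{enumerate}
\item Let $\sm\in\Lambda_D$ and $\sm'\in\Lambda_{D'}$ be distinct, and put $t\coloneqq\min\{\lambda_v(\sm,\alpha),\lambda_v(\sm',\alpha)\}$.
Then $t\le A_1\log(DD')$.
If $t\ge A_1$, then also $p_v\le4DD'$.
\item For every discriminant $D$ and all $t\ge A_1$ and $\epsilon>0$,
\[
\#\{\sm\in\Lambda_D:\lambda_v(\sm,\alpha)\ge t\}\ll_\epsilon|D|^\epsilon\bigl(1+|D|^{1/2}e^{-t/24}\bigr).
\]
\end{enumerate}
\end{proposition}

Finite places are treated in Section~\ref{ss:finite}, after some preparation, and the infinite place in Section~\ref{ss:infinite}.

\subsection{Congruent models}\label{ss:models}

Fix a prime $p$.
If $p$ is odd, put
\[
E_u\colon y^2=x(x-1)(x-u),\qquad F(U,J)\coloneqq(U^2-U+1)^3-2^{-8}JU^2(U-1)^2,
\]
and if $p=2$, put
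\[
E_u\colon y^2+uxy+y=x^3,\qquad F(U,J)\coloneqq U^3(U^3-24)^3-J(U^3-27).
\]
If $|z|_p\le1$ and $F(u,z)=0$, then $|u|_p\le1$, and $E_u$ has good reduction and $j$-invariant $z$; see \cite[Chapter~III, Section~1, and Appendix~A]{Sil09}.
If also $|z'|_p\le1$, then $|F(u,z')|_p\le|z-z'|_p$.
As $F$ is monic in $U$ of degree at most $12$, there is $u'$ with
\begin{equation}\label{eq:models}
F(u',z')=0\qquad\text{and}\qquad|u-u'|_p^{12}\le|z-z'|_p.
\end{equation}

Let $\cK$ be a finite extension of $\Q_p$, let $\fa$ be a nonzero proper ideal of its ring of integers $\OK$, and let $E$ be an elliptic curve over $\OK$ with geometric special fiber $\tE$.
Endomorphisms of the generic fiber extend to $E$.
The reduction maps $\End(E)\to\End(E\bmod\fa)\to\End(\tE)$ are injective, and the action on the Lie algebra is a ring homomorphism
\[
\Lie\colon\End(E\bmod\fa)\to\OK/\fa .
\]

\begin{lemma}\label{l:rigid}
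Suppose that $\fa$ is generated by an element of absolute value at most $1/3$.
Let $E$ and $E'$ be elliptic curves over $\OK$ that coincide modulo $\fa$.
Let $\phi\in\End(E)$ and $\phi'\in\End(E')$ coincide modulo $\fa$ and act on the Lie algebras by the same scalar $\beta\notin\Z$.
Then $j(E)=j(E')$.
\end{lemma}

\begin{proof}
Since $1/3<p^{-1/(p-1)}$, the ideal $\fa$ has topologically nilpotent divided powers.
We use the theorems of Grothendieck--Messing and Serre--Tate \cite[Chapter~V, Theorems~1.6 and~2.3]{Mes72}.
They attach to each homomorphism modulo $\fa$, functorially, a map on de Rham cohomology over $\OK$, and the homomorphism lifts modulo all powers of $\fa$ if this map respects the Hodge lines.
In particular, the identity modulo $\fa$ induces an isomorphism $H^1_{\mathrm{dR}}(E)\simeq H^1_{\mathrm{dR}}(E')$ that carries $\phi^*$ to $\phi'^*$.
The eigenvalues $\beta$ and $\overline\beta$ of these operators are distinct, so the Hodge lines are the kernels of $\phi^*-\beta$ and $\phi'^*-\beta$.
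They therefore correspond.
Hence $E$ and $E'$ are isomorphic modulo every power of $\fa$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:discs} at a prime $p$}\label{ss:finite}

Take $A_1\ge24$.
In both items we can assume that $t\ge12\log3$.
Let $\Sigma$ be $\{\sm,\sm'\}$ in item~$(i)$, and the set to be counted in item~$(ii)$.
The elements of $\Sigma$ are within $e^{-t}$ of each other.
By \eqref{eq:models} they have models over a common ring $\OK$, containing the square roots of their discriminants, that all coincide modulo
\[
\fa\coloneqq\{x\in\OK:|x|_p\le e^{-t/12}\}.
\]
Let $R_\fa\subseteq\End(\tE)$ be the endomorphism ring of the common reduction modulo $\fa$.
Write $\fa\cap\Z=q\Z$ with $q>0$, so that $q\ge\max\{p,e^{t/12}\}$.
For $\sm$ in $\Sigma$ of discriminant $D$, let $\phi_\sm\in R_\fa$ be the reduction of the endomorphism $\sqrt D$.
It has trace zero and degree $|D|$.

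For item~$(i)$, the element $n\coloneqq\phi_\sm\phi_{\sm'}+\phi_{\sm'}\phi_\sm$ is an integer.
By Cauchy--Schwarz $n^2\le4DD'$, with equality only if $\phi_\sm$ and $\phi_{\sm'}$ are proportional.
Applying $\Lie$ shows that $q$ divides $4DD'-n^2$.
So $q\le4DD'$ if they are not proportional.
If they are, then $D=d_k\fc^2$, $D'=d_k\fc'^2$ and $\fc'\phi_\sm=\pm\fc\phi_{\sm'}$.
Lemma~\ref{l:rigid} rules out the plus sign.
With the minus sign, $\Lie$ gives $2\fc\fc'\sqrt{d_k}\in\fa$, and again $q\le4DD'$.
This proves item~$(i)$.

For item~$(ii)$, Lemma~\ref{l:rigid} shows that the $\phi_\sm$ are pairwise distinct.
Let $\mathbf L$ be the group of elements of $R_\fa$ of trace zero that are killed by $\Lie$.
It is a lattice of rank at most three, for the integral inner product $\langle x,y\rangle\coloneqq\tr(x\overline y)$.
The $\phi_\sm$ lie in a single coset of $\mathbf L$ and on the sphere $\langle x,x\rangle=2|D|$.
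For $x$ in $\mathbf L$ the integer $\deg x=-x^2$ is killed by $\Lie$, so nonzero vectors of $\mathbf L$ have length at least $q^{1/2}$.
If $\mathbf L$ has rank three, then Minkowski's theorem shows that its covolume is $\gg q^{3/2}$, and next that its dual contains a nonzero vector of length $\ll q^{-1/2}$.
Whatever the rank, the $\phi_\sm$ are thus covered by $O(1+(|D|/q)^{1/2})$ affine planes.

It remains to show that a plane contains $O_\epsilon(|D|^\epsilon)$ of them.
Suppose it contains three, $\phi_0$, $\phi_0+a$ and $\phi_0+b$.
They are not collinear, so a point $\phi$ of the plane is determined by $X\coloneqq\langle\phi,a\rangle$ and $Y\coloneqq\langle\phi,b\rangle$.
On the intersection of the plane and the sphere, the orthogonal projection of $\phi$ to the span of $a$ and $b$ has constant length.
Hence
\[
\bigl(\langle b,b\rangle X-\langle a,b\rangle Y\bigr)^2+\bigl(\langle a,a\rangle\langle b,b\rangle-\langle a,b\rangle^2\bigr)Y^2
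\]
is constant there, equal to a positive integer of size $O(|D|^4)$.
For $\phi=\phi_\sm$ the numbers $X$ and $Y$ are integers.
In an imaginary quadratic field, the number of integers of a given norm is at most six times the number of divisors of that norm.
The divisor bound completes the proof.
\qed

\subsection{Proof of Proposition~\ref{p:discs} at infinity}\label{ss:infinite}

We first transfer the problem to $\HH$.

\begin{lemma}\label{l:tau}
There is an absolute constant $A_0$ with the following property.
Let $\tau$ be in the standard fundamental domain, and let $z\in\C$ satisfy $\lambda_\infty(z,j(\tau))\ge t\ge A_0$.
Then $z=j(\tau')$ for some $\tau'$ with $|\tau'-\tau|\le A_0e^{-t/3}\le1/4$.
\end{lemma}

\begin{proof}
Near the cusp, $e^{2\pi i\tau}$ is a convergent power series in $1/j(\tau)$ with leading term $1/j(\tau)$.
So if $\Im\tau$ exceeds a suitable constant, then $|z/j(\tau)-1|\ll e^{-t}$ and we can take $|\tau'-\tau|\ll e^{-t}$.
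The rest of the fundamental domain is relatively compact.
There $|z-j(\tau)|\ll e^{-t}$, and the claim holds because the local degree of $j$ never exceeds three.
\end{proof}

Write $\alpha=j(\tau)$ with $\tau$ in the fundamental domain, and assume $t\ge A_0$.
By the lemma, each $\sm$ in $\Lambda_D$ with $\lambda_\infty(\sm,\alpha)\ge t$ is the value of $j$ at a point
\[
\tau_\sm=\frac{-b+\sqrt D}{2a},\qquad a,b,c\in\Z,\quad b^2-4ac=D,
\]
that satisfies $|\tau_\sm-\tau|\ll e^{-t/3}$, $|\Re\tau_\sm|\le1$ and $\Im\tau_\sm\ge1/2$.
In particular $|b|\le2a\le2|D|^{1/2}$.

In item~$(i)$, either the real parts of $\tau_\sm$ and $\tau_{\sm'}$ or the squares of their imaginary parts are distinct rational numbers.
Bounding their denominators gives $|\tau_\sm-\tau_{\sm'}|\ge(DD')^{-3/2}/4$, and so $t\ll\log(DD')$.
In item~$(ii)$, the integer $b=-|D|^{1/2}\Re\tau_\sm/\Im\tau_\sm$ is confined to an interval of length $O(|D|^{1/2}e^{-t/3})$.
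For each $b$ there are $O_\epsilon(|D|^\epsilon)$ choices for the divisor $a$ of $b^2-D$.
\qed

\section{Dispersion of suborbits}\label{s:dispersion}

Here we prove Theorem~\ref{t:B}.
Proposition~\ref{p:discs} disposes of small discs and large primes.
At small supersingular primes we need the following sharper count, whose main terms can be summed over $S$.
For a prime $p$, put $m\coloneqq\ord_p(\fc)$.

\begin{proposition}\label{p:small}
There is an absolute constant $\eta$ in $(0,1/4)$ with the following property.
Suppose that $p$ does not split in $k$ and that $\max\{p,p^m\}\le|D|^\eta$.
Then for every subgroup $G$ of $\Pic(\cO_D)$, every $G$-orbit $O$ in $\Lambda_D$ and every $\alpha$ in $\C_p$,
\begin{align*}
n_1&\coloneqq\#\{\sm\in O:|\sm-\alpha|_p<1\}\ll p^{-1}\#G+|D|^{\frac12-\eta},\\
n_2&\coloneqq\#\{\sm\in O:|\sm-\alpha|_p\le p^{-24}\}\ll p^{-2}\#G+|D|^{\frac12-\eta}.
\end{align*}
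\end{proposition}

Its proof, in Section~\ref{ss:small}, uses the period bound of Section~\ref{ss:periods}.

\subsection{Toric periods}\label{ss:periods}

Suppose that $p$ does not split in $k$, and write $\cO\coloneqq\cO_D$.
Let $E$ be an elliptic curve over $\OK$ with $\End(E)=\cO$.
Then $R\coloneqq\End(\tE)$ is a maximal order in the quaternion algebra $B$ ramified at $p$ and $\infty$.
A subscript $\ell$ denotes the tensor product with $\Z_\ell$, and a hat the tensor product with $\widehat\Z$.
For every prime $\ell\ne p$ we have $R_\ell=\End(T_\ell E)$ and $R_\ell\cap k_\ell=\cO_\ell$.

Give the compact space $\cX\coloneqq B^\times\backslash\widehat B^\times/\widehat\Q^\times$ its invariant probability measure.
Let $R'$ be an order with $\cO+pR\subseteq R'\subseteq R$, and put $U\coloneqq\widehat{R'}{}^\times$.
Since $\widehat\cO^\times\subseteq U$, a right $U$-invariant function on $\cX$ restricts to a function on $\Pic(\cO)=k^\times\backslash\widehat k^\times/\widehat\cO^\times$.

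\begin{lemma}\label{l:period}
There are absolute constants $A_2>0$ and $\delta_0\in(0,1/2)$ such that the following holds.
Let $\pi$ be an infinite-dimensional irreducible subrepresentation of $L^2(\cX)$, and let $\varphi\in\pi$ be $U$-invariant of norm one.
Then every character $\chi$ of $\Pic(\cO)$ satisfies
\[
\Bigl|\sum_{g\in\Pic(\cO)}\varphi(g)\chi(g)\Bigr|\ll p^{A_2+m}|D|^{\frac12-\delta_0}.
\]
\end{lemma}

\begin{proof}
The representation $\pi$ is unramified outside $p$, and $\pi_p$ is trivial on $1+pR_p$.
Its Jacquet--Langlands transfer is therefore generated by a newform of weight two, trivial character and level dividing $p^3$.
In particular, it is tempered.
Spherical vectors are unique up to scalars, so $\varphi=\otimes\varphi_\ell$ with unit vectors $\varphi_\ell$.
Let $\pi_\chi$ be the automorphic induction of $\chi$, whose analytic conductor is $O(|D|)$, and let $\chi_k$ be the quadratic character of $k$.

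Waldspurger's formula (\cite{Wal85}, see \cite[Theorem~1.4]{YZZ13}) reads as follows, with finite $L$-functions and an absolute constant $c$:
\begin{equation}\label{eq:Wald}
\Bigl|\frac1{h(D)}\sum_g\varphi(g)\chi(g)\Bigr|^2
=c\,\frac{L(\frac12,\pi\times\pi_\chi)}{|d_k|^{1/2}L(1,\chi_k)^2L(1,\pi,\Ad)}\prod_\ell I_\ell,
\end{equation}
where
\[
I_\ell\coloneqq\frac{L_\ell(1,\chi_k)L_\ell(1,\pi,\Ad)}{\zeta_\ell(2)L_\ell(\frac12,\pi\times\pi_\chi)}
\int_{k_\ell^\times/\Q_\ell^\times}\langle\pi_\ell(g)\varphi_\ell,\varphi_\ell\rangle\chi_\ell(g)\,dg .
\]
Here $dg$ gives volume one to the image of the units of the maximal order of $k_\ell$, and $I_\ell=1$ if $\ell\nmid pD$.
By temperedness, the quotient of local factors is $O(1)$ for every $\ell$.
The group $k_p^\times/\Q_p^\times$ has volume at most two, so $I_p\ll1$.

Let $\ell\ne p$ divide $D$, and put $e\coloneqq\ord_\ell D$.
The integrand is constant on the cosets of the image of $\cO_\ell^\times$, each of which has volume at most $2|\fc|_\ell$.
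Represent a coset by $g\in\cO_\ell\smallsetminus\ell\cO_\ell$, and put $r\coloneqq\ord_\ell\nr(g)$.
Since $R_\ell\cap k_\ell=\cO_\ell$, the matrix $g$ has elementary divisors $1$ and $\ell^r$.
The bound for tempered spherical functions gives $|\langle\pi_\ell(g)\varphi_\ell,\varphi_\ell\rangle|\le(r+1)\ell^{-r/2}$.
The coset is determined by the ideal $g\cO_\ell$, which is the kernel of a ring homomorphism $\cO_\ell\to\Z/\ell^r\Z$.
A monic quadratic polynomial of discriminant $D$ has $O(\ell^{\min\{r,e\}/2})$ roots modulo $\ell^r$, so this bounds the number of cosets with a given $r$.
Summing over $r$ yields $I_\ell\ll(e+1)^2|\fc|_\ell$.
Altogether, $\prod_\ell I_\ell\ll_\epsilon|D|^\epsilon p^m/\fc$.

The class number formula gives $h(D)\ll_\epsilon|D|^\epsilon\fc\,|d_k|^{1/2}L(1,\chi_k)$, and $L(1,\pi,\Ad)\gg p^{-1}$ by \cite{HL94}.
So \eqref{eq:Wald} implies
\[
\Bigl|\sum_g\varphi(g)\chi(g)\Bigr|^2\ll_\epsilon p^{m+1}|D|^{\frac12+\epsilon}\,|L(\tfrac12,\pi\times\pi_\chi)|.
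\]
We finish with the subconvexity theorem of Michel and Venkatesh \cite[Theorem~1.2]{MV10}, whose implied constant is polynomial in the conductor of $\pi$.
It gives $L(\frac12,\pi\times\pi_\chi)\ll p^{O(1)}|D|^{1/2-\delta'}$ for an absolute $\delta'>0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:small}}\label{ss:small}

Fix $i$ in $\{1,2\}$ and a point $\sm_0$ counted by $n_i$, if there is one.
Let $E$ be a model of $\sm_0$ as in Section~\ref{ss:models}, with $\cK$ large enough to define the finitely many curves and isogenies below.
Use the notation of Section~\ref{ss:periods}, with
\[
R'\coloneqq R\ \text{ if }i=1,\qquad R'\coloneqq\End(E\bmod p^2)+pR\ \text{ if }i=2 .
\]

For $i=2$ we have $R'\ne R$.
Otherwise $\End(E\bmod p^2)\otimes\Z_p=R_p$ by Nakayama's lemma, and $\Lie$ extends to a ring homomorphism $R_p\to\OK/p^2\OK$.
This is impossible, because the target is commutative and the commutators of $R_p$ generate its maximal ideal, which contains $p$.
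As $R/pR$ has $p^4-p^2$ units and $R'/pR$ has at most $p^3$ elements, the index of $U$ in $\widehat R^\times$ lies between $p/2$ and $p^4$.

Let $\Psi$ be the indicator function of the image of $U$ in $\cX$.
For both values of $i$, Eichler's mass formula gives
\[
\mu\coloneqq\int_\cX\Psi\le\frac{12}{(p-1)[\widehat R^\times:U]}\ll p^{-i}.
\]

Let $\sm$ be counted by $n_i$.
Write $\sm=j(E/E[\fb])$, where $\fb$ is an invertible ideal of $\cO$ of norm prime to $p$ whose class is in $G$.
Let $g\in\widehat k^\times$ generate $\fb$, with $g_p=1$.
By \eqref{eq:models}, the curve $E/E[\fb]$ is isomorphic to $E$ modulo the maximal ideal if $i=1$, and modulo $p^2$ if $i=2$.
Composing the quotient map with this isomorphism gives $b\in R'$ with kernel $\tE[\fb]$.
For $\ell\ne p$, the elements $b$ and $g_\ell$ have the same kernel on $\tE[\ell^\infty]$, so $bg_\ell^{-1}\in R_\ell^\times$.
Moreover $b$ is a unit of $R'_p$, because its degree is prime to $p$.
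Hence $g^{-1}\in B^\times U$, and we conclude that
\[
n_i\le\sum_{g\in G}\Psi(g).
\]

Decompose $\Psi=\Psi_0+\sum_\pi\Psi_\pi$, where $\Psi_0$ is the projection to the one-dimensional subrepresentations of $L^2(\cX)$ and $\pi$ runs over the others.
The characters that contribute to $\Psi_0$ come, through the reduced norm, from characters of $\Z_p^\times$ of order at most two.
So $|\Psi_0|\le4\mu$.
Each $\Psi_\pi$ is $U$-invariant of norm at most one, and at most $\#(\cX/U)\ll p^5$ of them are nonzero.
Finally, the indicator function of $G$ is the average of the characters of $\Pic(\cO)$ that are trivial on $G$.
Lemma~\ref{l:period} now gives
\[
n_i\ll p^{-i}\#G+p^{5+A_2+m}|D|^{\frac12-\delta_0},
\]
and the proposition holds with $\eta\coloneqq\delta_0/(A_2+7)$.
\qed

\subsection{Proof of Theorem~\ref{t:B}}

One more lemma is needed, for split primes and for large primes.

\begin{lemma}\label{l:residue}
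Let $p$ be a prime, $\alpha\in\C_p$ and $\epsilon>0$.
The number of $\sm$ in $\Lambda_D$ with $|\sm-\alpha|_p<1$ is $O_\epsilon(|D|^\epsilon p^m)$ if $p$ splits in $k$, and
$O_\epsilon\bigl(|D|^\epsilon(p^m+|D|^{1/2}p^{-1/48})\bigr)$ otherwise.
\end{lemma}

\begin{proof}
Put $D_0\coloneqq D/p^{2m}$.
Extension of ideals gives a map $\Lambda_D\to\Lambda_{D_0}$ whose fibers have $h(D)/h(D_0)\le2p^m$ elements.
Each point is linked to its image by a cyclic isogeny of degree $p^m$.
By Kronecker's congruence, the images of the points being counted lie in at most $2m+1$ residue discs.

If $p$ splits, then a residue disc contains at most one point of $\Lambda_{D_0}$ \cite[Chapter~13, Theorem~13]{Lan87}.
In any case, the ring class field of $\cO_{D_0}$ has ramification index at most two at $p$.
So points of $\Lambda_{D_0}$ in one residue disc are within $p^{-1/2}$ of each other, and we apply Proposition~\ref{p:discs}$(ii)$ to $D_0$ with $t=\frac12\log p$.
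If this $t$ is smaller than $A_1$, then $p$ is bounded and the claim follows from the upper bound for $h(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Let $\varepsilon_1\in(0,1)$ be chosen below, and put $t\coloneqq\varepsilon_1\log|D|$.
The hypothesis gives $|D|\ge2^{1/\delta}$, so by taking $\delta$ small we can assume that $|D|$ is large in terms of $\varepsilon_1$.

By Proposition~\ref{p:discs}$(i)$, every $\sm$ in $O'_v$ satisfies $\lambda_v(\sm,\alpha_v)\le2A_1\log|D|$.
By Proposition~\ref{p:discs}$(ii)$, the terms larger than $t$ therefore contribute $O_{\varepsilon_1}(|D|^{1/2-\varepsilon_1/25})$ at each place.
Let $\Sigma_v$ be the sum of the remaining terms at $v$.

\partn{Case 1} $v=\infty$, or $v=p$ with $p^m>|D|^\eta$.
There are at most $1+1/\eta$ such places, and we use the trivial bound $\Sigma_v\le t\,\#G$.

\partn{Case 2} $p^m\le|D|^\eta$, and either $p$ splits in $k$ or $p>|D|^\eta$.
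Lemma~\ref{l:residue} gives $\Sigma_p\ll|D|^{1/2-\eta/49}$.

\partn{Case 3} $p$ satisfies the hypotheses of Proposition~\ref{p:small}.
Then
\[
\Sigma_p\le24n_1\log p+tn_2\ll\Bigl(\frac{\log p}p+\frac t{p^2}\Bigr)\#G+|D|^{\frac12-\eta}\log|D| .
\]

By Mertens' estimate, $\sum_{p\in S}(\log p)/p\ll\log(s+2)\le\delta\log|D|$.
Put $\delta_1\coloneqq\min\{\varepsilon_1/25,\eta/49\}$.
For an absolute constant $C\ge1$, the sum in the theorem is then at most
\[
C(\varepsilon_1+\delta)\,\#G\log|D|+O_{\varepsilon_1}\bigl(|D|^{\frac12-\delta_1+\delta}\bigr).
\]
It suffices to take $\varepsilon_1\coloneqq\varepsilon/(2C)$, and then $\delta$ small enough.

For the last assertion, take $\varepsilon_1\coloneqq\varepsilon/(s+1)$ and use the trivial bound of Case~1 at every place.
This argument relies only on Proposition~\ref{p:discs}, so it is effective.
\end{proof}

\section{Approximation of algebraic numbers}\label{s:approximation}

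We turn to Theorem~\ref{t:C}.
With its notation, put
\[
M\coloneqq p_v\,d\,(1+\nh(\alpha))\log|D|\ge2 .
\]
We must show that $\lambda_v(\sm,\alpha)\le M^{O(1)}$.
Liouville's inequality states that $-\log|\beta|_v\le[\Q(\beta):\Q]\nh(\beta)$ for algebraic $\beta\ne0$.
At a prime $p$ it gives
\begin{equation}\label{eq:Liouville}
\lambda_p(\sm,\alpha)\le d\,h(D)\bigl(\nh(\sm)+\nh(\alpha)+\log2\bigr)\le(M|D|)^{O(1)} .
\end{equation}
So there we may assume that $|D|$ exceeds any fixed power of $M$.
The essential case is the following one; the others are dealt with in Section~\ref{ss:proofC}.

\begin{proposition}\label{p:super}
Suppose that $\alpha$ is not a singular modulus, and that $v$ is a prime $p$ that does not split in $k$ and does not divide $\fc$.
Then $\lambda_p(\sm,\alpha)\le M^{O(1)}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{p:super}}

We use the following special case of Philippon's zero estimate.
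Degrees are taken with respect to $\cO(1,1,1)$.

\begin{theorem}[{\cite[Th\'eor\`eme~2.1]{Phi86}}]\label{t:zero}
There is an effective absolute integer $c_1\ge1$ with the following property.
Let $E\subset\PP^2$ be a complex Weierstrass elliptic curve, $W$ a subspace of $\Lie E^3$, and $N$ and $T$ positive integers with $3\mid T$.
Suppose that a form of multidegree $(N,N,N)$ is not identically zero on $E^3$, and that all its derivatives along $W$ of order at most $T$ vanish at the origin.
Then there is an abelian subvariety $H\ne E^3$ such that
\[
T^{r}\deg H\le c_1N^{3-\dim H},\qquad\text{where }r\coloneqq\dim W-\dim(W\cap\Lie H).
\]
\end{theorem}

Let $c_0$ be a large absolute constant, on which no implied constant in Steps~1 to~4 depends.
Put
\[
n\coloneqq\lceil c_0M^3\rceil,\qquad N\coloneqq n^2,\qquad T\coloneqq3c_1n^3 .
\]
We can assume that $|\sm-\alpha|_p<1$ and, by \eqref{eq:Liouville}, that
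\begin{equation}\label{eq:Dlarge}
|D|>c_0\,p^2N^4 .
\end{equation}
By \eqref{eq:models} there are $u_0$ and $u_1$ with
\begin{equation}\label{eq:u}
F(u_0,\sm)=F(u_1,\alpha)=0\qquad\text{and}\qquad|u_0-u_1|_p^{12}\le|\sm-\alpha|_p .
\end{equation}
The number $u_1$ has degree at most $12d$ and height $O(1+\nh(\alpha))$.

As $p\nmid\fc$, the field $\Q_p(\sqrt D,\sm)$ has ramification index at most two.
So $\Q_p(\sqrt D,u_0)$ has ramification index at most $24$.
Let $\cK$ be a finite unramified extension of the latter field, such that all endomorphisms of the reduction of $E\coloneqq E_{u_0}$ are defined over the residue field of $\cK$.
Let $\varpi$ be a uniformizer of $\cK$.
Put $\cO\coloneqq\cO_D=\End(E)$ and $R\coloneqq\End(\tE)$.
Then $R$ is a maximal quaternion order of reduced discriminant $p$, and $R\cap k=\cO$ because $p\nmid\fc$.

\partn{Step 1. A relation among short endomorphisms}
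For the quadratic form $\deg$, the lattice $R$ has covolume $p/4$, and $1$ is a shortest vector.
By Minkowski's second theorem, $R$ contains $\Q$-linearly independent elements $\psi_1=1,\psi_2,\psi_3,\psi_4$ with
\[
\deg\psi_2,\ \deg\psi_3\ll p\qquad\text{and}\qquad\deg\psi_4\ll p^2 .
\]
Consider the equation
\begin{equation}\label{eq:relation}
\gamma_1\psi_1+\gamma_2\psi_2+\gamma_3\psi_3=0,\qquad\gamma_1,\gamma_2,\gamma_3\in\cO .
\end{equation}
Taking inner products with $\psi_1,\dots,\psi_4$ turns it into four linear equations in six integer unknowns, with integer coefficients of size $(p|D|)^{O(1)}$.
By Siegel's lemma it has a nonzero solution with $|\gamma_i|\le(p|D|)^{O(1)}$.

Choose $\gamma_l$ of largest $p$-adic absolute value, multiply the solution by $\overline{\gamma}_l$, and divide it by the $p$-part of the integer $\gamma_l\overline\gamma_l$.
The result is still in $\cO^3$, because $\cO\otimes\Z_p$ is the valuation ring of the field $k\otimes\Q_p$.
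After renumbering, we may thus assume that $|\gamma_3|_p=1$.
One of $\psi_1,\psi_2,\psi_3$ equals $1$.

\partn{Step 2. The matrix}
On $E_u$ use the affine coordinates $z=-x/y$ and $w=-1/y$, in which the origin is $(0,0)$.
The curve is given by a cubic $\Xi\in\Z[u][z,w]$ of degree one in $u$, and
\[
\nabla\coloneqq\frac{\partial\Xi}{\partial w}\frac{\partial}{\partial z}-\frac{\partial\Xi}{\partial z}\frac{\partial}{\partial w}
\]
is a nowhere vanishing invariant vector field.
Let $z_i$, $w_i$ and $\nabla_i$ be the corresponding objects on the $i$-th factor of $E_u^3$, and put
\[
\partial_1\coloneqq\gamma_3\nabla_1-\gamma_1\nabla_3,\qquad\partial_2\coloneqq\gamma_3\nabla_2-\gamma_2\nabla_3 .
\]
These fields span the plane $W\coloneqq\{\sum\xi_i\nabla_i:\sum\gamma_i\xi_i=0\}$.
Form the matrix
\[
\mathbf M(u)\coloneqq\Bigl(\partial_1^a\partial_2^b\bigl(z_1^{e_1}z_2^{e_2}z_3^{e_3}\bigr)(0)\Bigr),
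\]
with $N^3$ rows indexed by $0\le e_1,e_2,e_3<N$, and columns indexed by $a,b\ge0$ with $a+b\le T$.
Each $\partial_i$ raises by at most one both the degree in $u$ and the total degree in the $z_l$ and $w_l$.
So each entry lies in $\cO[u]$ and has degree at most $T$, and the sum of the absolute values of its coefficients is at most $(pn|D|)^{O(T)}$.

\partn{Step 3. A minor that is not small at $u_1$}
We claim that $\mathbf M(u_1)$ has rank $N^3$.
Suppose not.
The monomials are linearly independent on $E_{u_1}^3$, so Theorem~\ref{t:zero} provides an abelian subvariety $H$.
Since $T^2>c_1N^3$, we have $r\le1$.
Since $T>c_1N$, we cannot have $r=1$ and $\dim H=2$.
So $\Lie H$ is either $W$ or a line in $W$.

As $E_{u_1}$ has no complex multiplication, $\Lie H$ is defined over $\Q$ in the basis $\nabla_1,\nabla_2,\nabla_3$.
If $\Lie H=W$, then $(\gamma_1,\gamma_2,\gamma_3)$ is a multiple of a rational vector, and \eqref{eq:relation} contradicts the independence of the $\psi_i$.

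So $H$ is the image of a map $(a_1,a_2,a_3)\colon E_{u_1}\to E_{u_1}^3$, where the $a_i$ are coprime integers with $\sum a_i\gamma_i=0$.
From $3\sum a_i^2=\deg H\le c_1N^2$ we get $a_i\ll N$.
Write $\{1,2,3\}=\{i,l,l'\}$ with $a_i\ne0$, and put
\[
\rho\coloneqq a_i\psi_l-a_l\psi_i,\qquad\rho'\coloneqq a_i\psi_{l'}-a_{l'}\psi_i .
\]
These elements of $R$ are linearly independent over $\Q$ and have degree $O(pN^2)$.
By \eqref{eq:relation} we have $\gamma_l\rho+\gamma_{l'}\rho'=0$, and $\gamma_l$ and $\gamma_{l'}$ are not both zero.
Therefore $\rho\,\overline{\rho'}$ lies in $R\cap k=\cO$ but not in $\Z$.
Every such element has degree at least $|D|/4$, so $|D|\ll p^2N^4$.
This contradicts \eqref{eq:Dlarge} and proves the claim.

Let $\Delta(u)\in\cO[u]$ be a minor of $\mathbf M(u)$ of size $N^3$ with $\Delta(u_1)\ne0$.
The number $\Delta(u_1)$ has degree at most $24d$, and by Step~2 its height is $O\bigl(N^3T(\log(pn|D|)+\nh(\alpha))\bigr)$.
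Liouville's inequality gives
\begin{equation}\label{eq:lower}
-\log|\Delta(u_1)|_p\ll Mn^9\log n .
\end{equation}

\partn{Step 4. The same minor is small at $u_0$}
Let $\cB$ be the kernel of the homomorphism
\[
E^3\to E,\qquad(x_1,x_2,x_3)\mapsto\gamma_1x_1+\gamma_2x_2+\gamma_3x_3
\]
of abelian schemes over $\OK$.
Since $\gamma_3$ is \'etale, $\cB$ is a smooth and proper group scheme of relative dimension two.
The invariant fields $\partial_1$ and $\partial_2$ are tangent to it.
By \eqref{eq:relation}, the special fiber of $\cB$ contains the elliptic curve $C$ that is the image of the closed immersion $(\psi_1,\psi_2,\psi_3)$.
Let $\cL$ be the restriction of $\cO(N,N,N)$ to $\cB$.
For an absolute constant $c_2$,
\[
\dim H^0(C,\cL|_C)=\deg\cL|_C=3N(\deg\psi_1+\deg\psi_2+\deg\psi_3)\le c_2\,pN .
\]

Let $\cJ$ be the ideal sheaf of $C$ in $\cB$.
Both schemes are regular, so $\cJ^i/\cJ^{i+1}$ is the $i$-th symmetric power of the rank two bundle $\cJ/\cJ^2$ on $C$.
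The class of $\varpi$ generates a trivial subbundle of $\cJ/\cJ^2$.
The quotient is the conormal bundle of $C$ in the special fiber, which is trivial because $C$ is a subgroup.
Hence $\cJ^i/\cJ^{i+1}$ has a filtration with $i+1$ quotients isomorphic to $\cO_C$.
It follows that for every $\nu\ge1$,
\begin{equation}\label{eq:length}
\length_{\OK}H^0(\cB,\cL/\cJ^\nu\cL)\le\sum_{i<\nu}(i+1)\,c_2\,pN\le c_2\,pN\nu^2 .
\end{equation}

Take $\nu\coloneqq\lfloor N^2/(4c_2p)\rfloor$.
For $c_0$ large we have $\nu\ge4T$, because $p\le M$.
Let $V$ be the free $\OK$-module on the $N^3$ monomials of Step~2.
Homogenizing them gives a map $V\to H^0(\cB,\cL)$.
Let $V'$ be the kernel of the induced map to $H^0(\cB,\cL/\cJ^\nu\cL)$.
By \eqref{eq:length}, $V/V'$ has length at most $N^3\nu/4$.

Let $\mathfrak m$ be the maximal ideal of the local ring of $\cB$ at the origin of the special fiber.
This point lies on $C$, so each $\Theta$ in $V'$ restricts to an element of $\mathfrak m^\nu$.
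A derivation maps $\mathfrak m^{i}$ into $\mathfrak m^{i-1}$, and evaluation on the zero section maps $\mathfrak m$ into $\varpi\OK$.
Therefore
\[
(\partial_1^a\partial_2^b\Theta)(0)\in\varpi^{\nu-T}\OK\qquad\text{for all }\Theta\in V'\text{ and }a+b\le T .
\]
Computing the minor in a basis of $V'$ instead of the monomial basis of $V$, we find
\[
\ord_\varpi\Delta(u_0)\ge N^3(\nu-T)-\length(V/V')\ge N^3\nu/2 .
\]
Since $\cK$ has ramification index at most $24$, this gives
\begin{equation}\label{eq:upper}
-\log|\Delta(u_0)|_p\gg n^{10}/p ,
\end{equation}
where the left side may be infinite.

\partn{Step 5. Conclusion}
As $p\le M$ and $n\ge c_0M^3$, the bounds \eqref{eq:lower} and \eqref{eq:upper} show that $|\Delta(u_0)|_p<|\Delta(u_1)|_p$ when $c_0$ is large.
The coefficients of $\Delta$ and the numbers $u_0$ and $u_1$ are $p$-adically integral, so
\[
|u_0-u_1|_p\ge|\Delta(u_0)-\Delta(u_1)|_p=|\Delta(u_1)|_p .
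\]
With \eqref{eq:u} and \eqref{eq:lower}, we obtain $\lambda_p(\sm,\alpha)\ll Mn^9\log n\le M^{O(1)}$.
\qed

\subsection{Proof of Theorem~\ref{t:C}}\label{ss:proofC}

Suppose first that $\alpha$ is a singular modulus, of discriminant $D'$.
Then $\log|D'|\ll1+\nh(\alpha)$ by \eqref{eq:heights}, and Proposition~\ref{p:discs}$(i)$ with $\sm'=\alpha$ gives $\lambda_v(\sm,\alpha)\ll M$.
From now on $\alpha$ is not a singular modulus.

We use that, for a prime power $q$, the polynomial $\Phi_q$ is monic of degree at most $2q$ in each variable, and that its coefficients have size $\exp(O(q\log q))$ \cite{Coh84}.

\partn{Case 1} $v=\infty$.
We apply David's theorem \cite[Th\'eor\`eme~2.1]{Dav95} to two periods, in the following weakened form.
Let $g_2$, $g_3$ and $\beta$ lie in a number field of degree $d'$.
Let $\omega_1,\omega_2$ be a basis of the periods of the elliptic curve $y^2=4x^3-g_2x-g_3$, with $\tau\coloneqq\omega_2/\omega_1$ in the fundamental domain.
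If $\beta\ne\tau$, then
\[
-\log|\omega_2-\beta\omega_1|\le\bigl(1+d'+\nh(g_2)+\nh(g_3)+\nh(\beta)+\Im\tau\bigr)^{O(1)} .
\]

Take $g_2=g_3=27\alpha/(\alpha-1728)$, so that $j(\tau)=\alpha$.
Then $\Im\tau\ll\log(2+|\alpha|)\ll M$.
The number $g_2\omega_1^4$ is bounded, so $\log|\omega_1|\le O(M)$.
We can assume that $t\coloneqq\lambda_\infty(\sm,\alpha)\ge A_0$.
Lemma~\ref{l:tau} gives $\beta$ with $j(\beta)=\sm$ and $0<|\tau-\beta|\ll e^{-t/3}$.
As in Section~\ref{ss:infinite}, $\beta$ is quadratic of height $O(\log|D|)$.
David's bound now yields $t\le M^{O(1)}$.

\partn{Case 2} $v=p$ does not divide $\fc$.
By Proposition~\ref{p:super} we can assume that $p$ splits in $k$.
We can also assume that $|\sm-\alpha|_p<1$ and, by \eqref{eq:Liouville}, that $|D|>4p^2$.
The reduction of $\sm$ is ordinary with endomorphism ring $\cO_D$ \cite[Chapter~13, Theorem~12]{Lan87}.
It does not lie in $\F_{p^2}$, for otherwise Frobenius would be an element of $\cO_D\smallsetminus\Z$ of norm $p^2$.

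Let $\sigma\in\Gal(\overline{\Q}_p|\Q_p)$ lift the $p$-th power map.
It acts on $\Lambda_D$ as an ideal of norm $p$, so $\Phi_p(\sm,\sigma\sm)=0$.
By Kronecker's congruence, modulo the maximal ideal we have
\[
\frac{\partial\Phi_p}{\partial X}(\sm,\sigma\sm)\equiv0\qquad\text{and}\qquad
\frac{\partial\Phi_p}{\partial Y}(\sm,\sigma\sm)\equiv\sm^{p^2}-\sm\not\equiv0 .
\]
Since $|\sigma\alpha-\sigma\sm|_p=|\alpha-\sm|_p<1$, Taylor's formula gives
\[
|\Phi_p(\alpha,\sigma\alpha)|_p=|\alpha-\sm|_p\ne0 .
\]
The number $\Phi_p(\alpha,\sigma\alpha)$ has degree at most $d^2$ and height $O(p(\nh(\alpha)+\log p))$.
Liouville's inequality finishes this case.

\partn{Case 3} $v=p$ and $m\coloneqq\ord_p\fc\ge1$.
We can assume that $\lambda_p(\sm,\alpha)>2A_1\log|D|$.
All conjugates of $\sm$ over $\Q_p(\alpha)$ are at the same distance from $\alpha$, so by Proposition~\ref{p:discs}$(i)$ they equal $\sm$.
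Thus $[\Q_p(\sqrt D,\sm):\Q_p]\le2d$.
Put $D_0\coloneqq D/p^{2m}$.
The ring class field $k(\sm)$ is totally ramified above $p$ over that of $\cO_{D_0}$, with relative degree $h(D)/h(D_0)\ge p^m/6$.
Hence $p^m\le12d$.

Choose $\sm_0$ in $\Lambda_{D_0}$ with $\Phi_{p^m}(\sm_0,\sm)=0$.
Then $|\Phi_{p^m}(\sm_0,\alpha)|_p\le|\sm-\alpha|_p$, so some root $\alpha_0$ of $\Phi_{p^m}(X,\alpha)$ satisfies
\[
\lambda_p(\sm,\alpha)\le24d\,\lambda_p(\sm_0,\alpha_0).
\]
The number $\alpha_0$ is not a singular modulus, and its degree and height are at most $M^{O(1)}$.
Case~2 applied to $\sm_0$ and $\alpha_0$ completes the proof.
\qed

\section{Proof of Theorem~\ref{t:A} and Corollary~\ref{c:modular}}\label{s:proof}

Theorem~\ref{t:B} shows that a solution of large discriminant yields a single very good approximation to a conjugate of $\alpha$.
Theorem~\ref{t:C} then bounds the discriminant, and Proposition~\ref{p:discs} shows that such solutions are far apart.

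\subsection{Proof of Theorem~\ref{t:A}}

Put $Q\coloneqq2d(s+1)$.

\begin{lemma}\label{l:single}
There is $\kappa_0$, depending only on $\theta$, with the following property.
For every $D$ in $\cD$ with $|D|>Q^{\kappa_0}$ there are $v$ in $S\cup\{\infty\}$, a conjugate $\alpha'$ of $\alpha$, and $\sm'\ne\alpha'$ in $\Lambda_D$, such that
\[
\lambda_v(\sm',\alpha')\ge\max\bigl\{|D|^{1/4},\ \theta\nh(\alpha)/Q\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $\sm\in\Lambda_D$ satisfy \eqref{eq:theta}, and let $G$ be the image of $\Gal(\Qalg|k(\alpha))$ in $\Pic(\cO_D)$.
Then $\#G\ge h(D)/d$.
By \eqref{eq:heights}, for $\kappa_0$ large the number $Z\coloneqq\#G\cdot\nh(\sm,\alpha)$ satisfies
\begin{equation}\label{eq:Z}
Z\ge\max\bigl\{\#G\log|D|,\ |D|^{1/2}/d,\ \nh(\alpha)\bigr\}.
\end{equation}

Each $\sigma$ in $\Gal(\Qalg|\Q)$ either commutes with the action of $\Pic(\cO_D)$ or inverts it, so $\sigma(G\sm)$ is a $G$-orbit.
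The Galois orbit of $(\sm,\alpha)$ is partitioned into the sets $\sigma(G\sm)\times\{\sigma\alpha\}$.
For each $v$ in $S\cup\{\infty\}$, choose one of these sets, $O_v\times\{\alpha_v\}$, on which the mean of $\lambda_v$ is at least $m_v(\sm,\alpha)$.
Note that $\alpha_v\notin O_v$.
Let $\lambda^*$ be the largest of the numbers $\lambda_v(\sm',\alpha_v)$, for $v$ in $S\cup\{\infty\}$ and $\sm'$ in $O_v$.

Let $\delta$ be given by Theorem~\ref{t:B} for $\varepsilon=\theta/4$.
For $\kappa_0$ large we have $|D|^\delta\ge4Q/\theta$.
Then \eqref{eq:theta}, Theorem~\ref{t:B} and \eqref{eq:Z} give
\[
\theta Z\le(s+1)\lambda^*+\frac\theta4\#G\log|D|+|D|^{\frac12-\delta}\le(s+1)\lambda^*+\frac\theta2Z .
\]
By \eqref{eq:Z} again, $\lambda^*\ge(\theta/Q)\max\{|D|^{1/2},\nh(\alpha)\}$.
This implies the lemma if $\kappa_0$ is large enough.
\end{proof}

To prove item~$(i)$, let $D$ be in $\cD$.
If $|D|\le Q^{\kappa_0}$, then $|D|\le(dP)^{2\kappa_0}$, because $s+1\le P$.
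Otherwise, Lemma~\ref{l:single} and Theorem~\ref{t:C} give
\[
|D|^{1/4}\le\bigl(dP(1+\nh(\alpha))\log|D|\bigr)^A ,
\]
and hence $|D|\le\bigl(dP(1+\nh(\alpha))\bigr)^{O(1)}$.

To prove item~$(ii)$, let $\kappa\ge\kappa_0$ be large in terms of $\theta$.
Lemma~\ref{l:single} attaches a pair $(v,\alpha')$ to each $D$ in $\cD$ with $|D|>Q^\kappa$.
There are $d(s+1)$ possible pairs, so it is enough to show that none occurs three times.
Suppose that $(v,\alpha')$ is attached to $D_1$, $D_2$ and $D_3$, with
\[
Q^\kappa<|D_1|<|D_2|<|D_3| .
\]
Let $\sm_1,\sm_2,\sm_3$ be the singular moduli given by the lemma, and put $t_i\coloneqq\lambda_v(\sm_i,\alpha')\ge|D_i|^{1/4}$.
For $\kappa$ large we have $t_1,t_2\ge A_1$ and $t_3>2A_1\log|D_3|$.
Proposition~\ref{p:discs}$(i)$, applied first to $\sm_1,\sm_2$ and then to $\sm_2,\sm_3$, gives
\[
p_v\le4|D_2|^2\qquad\text{and}\qquad t_2\le2A_1\log|D_3| .
\]
On the other hand, $d\le Q\le|D_2|\le t_2^4$ and $\nh(\alpha)\le Qt_2/\theta$.
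So $p_v$, $d$ and $\nh(\alpha)$ are all at most $(\log|D_3|)^{O_\theta(1)}$.
Theorem~\ref{t:C} now yields
\[
|D_3|^{1/4}\le t_3\le(\log|D_3|)^{O_\theta(1)} .
\]
Since $|D_3|>2^\kappa$, this is false for $\kappa$ large.
Item~$(ii)$ follows.

The constant $\kappa$ has been obtained effectively from $\theta$ and $\delta$.
So the last assertion of Theorem~\ref{t:A} follows from that of Theorem~\ref{t:B}.
\qed

\subsection{Proof of Corollary~\ref{c:modular}}

After replacing $f$ by $1/f$ if needed, we can assume that $f$ vanishes at a point $\tau_0$ of $\HH$.
Let $X$ be the smooth projective curve with function field $\Qalg(j,f)$.
The functions $j$ and $f$ factor through a holomorphic map $\HH\to X(\C)$.
The image $x_0$ of $\tau_0$ is a zero of $f$, so it is algebraic, and so is $\alpha\coloneqq j(\tau_0)$.

We use the standard properties of local and global heights \cite[Chapter~2]{BG06}.
The divisor $(x_0)$ is bounded above by the divisor of zeros of $f$, and also by that of $j-\alpha$.
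So at each place $v$, the local height of an algebraic point $x$ relative to $(x_0)$ is at most
\[
\min\bigl\{\max\{0,-\log|f(x)|_v\},\ \lambda_v(j(x),\alpha)\bigr\}+c_v ,
\]
where the constants $c_v\ge0$ depend only on $f$ and vanish for almost all $v$.
The same holds for the Galois conjugates of these data.

Let $x$ be the image of a quadratic point $\tau$, of discriminant $D$, such that $f(\tau)$ is an $S$-unit.
Put $\sm\coloneqq j(\tau)$.
We can assume that $|D|$ is large in terms of $f$, and in particular that $\sm\ne\alpha$.
Use the first term of the minimum outside $S\cup\{\infty\}$, and the second term on $S\cup\{\infty\}$.
This shows that the height of $x$ relative to $(x_0)$ is at most $m_S(\sm,\alpha)+O_f(1)$, uniformly in $S$.
Since $(x_0)$ is ample, this height is also at least $2\theta\nh(\sm)-O_f(1)$, for some $\theta\in(0,1]$ depending only on $f$.
By \eqref{eq:heights} and the inequality $\nh(\sm,\alpha)\le\nh(\sm)+\nh(\alpha)$, we obtain \eqref{eq:theta}.
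The corollary now follows from Theorem~\ref{t:A}.
\qed

\end{document}
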